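\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title[Spectral multipliers and strictly convex boundaries]{Spectral multipliers in the Stein--Tomas range on manifolds with strictly convex boundary in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold of dimension $n$, theorems of Sogge and of Seeger and Sogge give the sharp order of Bochner--Riesz summability and the sharp H\"ormander multiplier theorem on $L^p$ when $\max\{p,p'\}\geq 2(n+1)/(n-1)$. The spectral cluster estimates behind them are false in part of this range if there is a convex boundary. We show that both theorems nevertheless hold, in the whole range and in every dimension, for the Dirichlet Laplacian of a compact manifold with strictly convex boundary. The corresponding bound for the maximal Bochner--Riesz operator is obtained as well.
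\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth, compact, connected Riemannian manifold of dimension $n\geq 2$, possibly with boundary, and let $L=-\Delta$ be its Laplace--Beltrami operator with Dirichlet boundary conditions. Every bounded function $F$ defines an operator $F(\sqrt L)$ on $L^2(M)$, and one would like to know how much regularity of $F$ makes it bounded on $L^p(M)$. The model case is that of the Bochner--Riesz means
\[
S_\lambda^\delta=(1-L/\lambda^2)_+^\delta .
\]
Throughout the paper we write
\[
q=\frac{2(n+1)}{n-1},\qquad s(p)=n\Bigl|\frac12-\frac1p\Bigr| .
\]
We denote by $W_r^s$ the $L^r$ Sobolev space of order $s$ on $\R$, and fix a nonzero $\chi_0\in C_c^\infty(0,\infty)$. In the absence of a boundary one has the following classical result.

\begin{thm}[Sogge \cite{So87}, Seeger and Sogge \cite{SeSo}]\label{thm:closed}
Suppose that $\partial M=\emptyset$, $1<p<\infty$ and $\max\{p,p'\}\geq q$. If $F$ is bounded, is continuous on $(0,\infty)$, and satisfies
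\begin{equation}\label{eq:horm}
\sup_{t>0}\|\chi_0\,F(t\cdot)\|_{W_2^s}<\infty
\end{equation}
for some $s>s(p)$, then $F(\sqrt L)$ is bounded on $L^p(M)$. The means $S_\lambda^\delta$ are uniformly bounded on $L^p(M)$ if $\delta>s(p)-1/2$.
\end{thm}

The proof rests on the spectral cluster estimate of \cite{So88},
\begin{equation}\label{eq:cluster}
\|\one_{[\lambda,\lambda+1]}(\sqrt L)\|_{L^2\to L^p}\leq C(1+\lambda)^{s(p)-1/2},\qquad q\leq p\leq\infty .
\end{equation}
Assume now that $\partial M$ is nonempty and strictly convex, i.e., that its second fundamental form is positive definite, as for a Euclidean ball. Then the whispering gallery modes violate \eqref{eq:cluster} for all $p$ below
\[
q_*=\frac{6n+4}{3n-4}>q
\]
(see \cite{Gr,SmSo07}). Our main result is that they do not affect the multiplier theorem.

\begin{thm}\label{thm:main}
Suppose that $\partial M$ is strictly convex, with $n\geq2$ arbitrary.
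\begin{itemize}
\item[(i)] Let $1<p<\infty$ and $\max\{p,p'\}\geq q$. If a continuous function $F$ on $(0,\infty)$ satisfies \eqref{eq:horm} for some $s>s(p)$, then $F(\sqrt L)$ is bounded on $L^p(M)$.
\item[(ii)] If $q\leq p\leq\infty$ and $\delta>s(p)-1/2$, then
\[
\Bigl\|\sup_{\lambda>0}|S_\lambda^\delta f|\Bigr\|_p\leq C\|f\|_p .
\]
In particular the $S_\lambda^\delta$ are uniformly bounded on $L^p(M)$ and on $L^{p'}(M)$.
\end{itemize}
\end{thm}

By transplantation to $\R^n$ \cite{KST}, neither $s(p)$ in (i) nor $s(p)-1/2$ in (ii) can be replaced by a smaller number.

The question of sharp Bochner--Riesz summability on manifolds with boundary was taken up by Sogge \cite{So02}, who settled the cases $p=1,\infty$ and left the other exponents open; see \cite{Xu} for the multiplier theorem with $s>n/2$. By \cite{So02,COSY}, sharp summability on $L^p$ follows from finite propagation speed whenever \eqref{eq:cluster} holds for that $p$. For a strictly concave boundary \eqref{eq:cluster} is true for all $p\geq q$ \cite{Gr,SmSo95}. For a general boundary it was proved by Smith and Sogge \cite{SmSo07} for $p\geq8$ if $n=2$, $p\geq5$ if $n=3$, and $p\geq4$ if $n\geq4$. The recent preprint \cite{Clu} reaches the range $p\geq q_*$ that they had conjectured. This is the widest range that we know of in the literature for a general strictly convex boundary, and it is the limit of any argument based on \eqref{eq:cluster}. Theorem~\ref{thm:main} covers the remaining interval $q\leq p<q_*$.

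Both parts of Theorem~\ref{thm:main} will be deduced from estimates at a single frequency scale.

\begin{prp}\label{prp:main}
Suppose that $\partial M$ is strictly convex, $q\leq p\leq\infty$ and $s>s(p)$. For all continuous $F$ supported in $[1/4,4]$ and all $\lambda>0$,
\begin{align}
\label{eq:main1}\|F(\sqrt L/\lambda)f\|_p&\leq C\|F\|_{W_2^s}\|f\|_p,\\
\label{eq:main2}\Bigl\|\Bigl(\int_1^2|F(t\sqrt L/\lambda)f|^2\,dt\Bigr)^{1/2}\Bigr\|_p&\leq C\|F\|_{W_1^s}\|f\|_p .
\end{align}
\end{prp}

The usual proof of such bounds goes from $L^q$ to $L^2$ by H\"older's inequality and returns to $L^q$ by \eqref{eq:cluster}. In our setting the second step has a loss, which we recover in the first. A wave that meets the boundary at a small angle $\theta$ is reflected about $1/\theta$ times per unit time. It stays within distance about $\theta^2$ of the boundary, and it keeps its angle for a long time. We therefore split $f$ dyadically according to the distance from $\partial M$. Each layer excites only angles that are bounded below in terms of that distance, so it satisfies an $L^2\to L^q$ estimate with its own loss, and its small volume pays for this loss. The use of an extra weight to improve the H\"older step goes back, for sublaplacians, to Hebisch \cite{He} and to M\"uller and Stein \cite{MS}. Weights that change from piece to piece, with summation postponed until after H\"older's inequality, appear in the work of Martini and M\"uller \cite{MM}.

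The difficulty is to make the loss small enough. Applying the boundaryless estimate between consecutive reflections, as in \cite{SmSo07}, costs $\theta^{-1/q}=\theta^{-(n-1)/(2n+2)}$. A layer of thickness $\theta^2$ gains only $\theta^{2/(n+1)}$, which is insufficient in high dimensions. The main step of the paper lowers the cost to $\theta^{-1/(n+1)}$. In Melrose's normal form \cite{Me}, the Neumann data of a spectral cluster concentrate near the zeros of the Airy function. We apply the decoupling theorem of Bourgain and Demeter \cite{BD} at the scale of one reflection. The decoupled pieces disperse along the boundary over many reflections, and what is left in the normal direction is the $L^1$-norm of a short exponential sum.

In \S\ref{sec:traces} we estimate functions on $M$ in terms of their Cauchy data. The normal form is introduced in \S\ref{sec:airy}, and the decoupling argument occupies \S\ref{sec:sums}. These results are combined in \S\ref{sec:cluster} into a substitute for \eqref{eq:cluster}. In \S\ref{sec:angle} we control the angle of incidence over long times, and in \S\ref{sec:end} we prove Proposition~\ref{prp:main} and Theorem~\ref{thm:main}.

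\section{Cauchy data and extension by zero}\label{sec:traces}

From now on $\partial M$ is strictly convex, and $h>0$ is a small parameter. We write $A\lesssim B$ if $A\leq CB$, and $A\lessapprox B$ if $A\leq C_\eps h^{-\eps}B$ for every $\eps>0$. Norms without a subscript are $L^2$-norms, and $H_h^k$ is the semiclassical Sobolev space. For semiclassical calculus we refer to \cite{Zw}. We set
\[
\kappa=\frac12-\frac1q=\frac1{n+1},\qquad \gamma=\min\Bigl\{\kappa,\frac1q\Bigr\},
\]
and note that $1/q=(n-1)\kappa/2=n\kappa-1/2$.

Embed $M$ in a closed Riemannian manifold $\tM$ of the same dimension. Near $\partial M$ we use coordinates $x=(x',x_n)$, where $x'\in\partial M$ and $x_n$ is the signed distance from $\partial M$, positive in $M$. Conjugating $\Delta$ by a smooth positive function changes $L^p$-norms only by bounded factors. We may thus assume that the measure is a product near $\partial M$, and that there
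\[
P:=-h^2\Delta-1=(hD_n)^2+R(x_n)-1=(hD_n)^2-Z+x_nR_1(x_n).
\]
Here $D_n=-i\partial_n$, and $R(x_n)$, $R_1(x_n)$ and $Z=1-R(0)$ are symmetric semiclassical differential operators of order two on $\partial M$. The principal symbol of $Z$ is $z=1-|\xi'|^2$. Strict convexity means that the principal symbol $r_1$ of $R_1(0)$ is a positive definite quadratic form in $\xi'$. Put
\begin{gather*}
W=|Z|+h^{2/3},\qquad \cN(u)=\|u\|+h^{-1}\|Pu\|,\\
\tr_0u=u|_{\partial M},\qquad \tr_1u=h\partial_nu|_{\partial M}.
\end{gather*}
Green's formula reads
\begin{equation}\label{eq:green}
\langle Pu,v\rangle_M-\langle u,Pv\rangle_M=h\langle\tr_1u,\tr_0v\rangle-h\langle\tr_0u,\tr_1v\rangle .
\end{equation}

We say that a function on $M$ (or on $\tM$) has \emph{bounded frequency} if it is a combination of eigenfunctions of $L$ (or of the Laplacian of $\tM$) with eigenvalues $O(h^{-2})$. All its $H_h^k$-norms are then controlled by its $L^2$-norm.

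Let $\phi\in C_c^\infty(\R)$ and $\chi=\chi(x_n)$ be real cutoffs, and put $v_\delta=\chi\,\phi(Z/\delta)v$. If $v$ is defined on $\tM$, or is defined on $M$ with $\tr_0v=0$, then integration by parts gives
\begin{multline}\label{eq:energy}
\|hD_nv_\delta\|^2+\langle(x_nR_1-Z)v_\delta,v_\delta\rangle
=\|h\chi'\phi(Z/\delta)v\|^2\\
+\operatorname{Re}\bigl\langle\chi\,\phi(Z/\delta)Pv+\chi\,x_n[R_1,\phi(Z/\delta)]v,\,v_\delta\bigr\rangle .
\end{multline}
The commutator is $O(h/\delta)$ from $H_h^3(\partial M)$ to $L^2(\partial M)$. This follows by writing $\phi(Z/\delta)$ as an integral of the operators $e^{itZ/\delta}$.

The first part of the next lemma is Rellich's estimate. For results close to the second part, see \cite{CHT,Ga}.

\begin{lem}\label{lem:trace}
\begin{itemize}
\item[(i)] If $u$ has bounded frequency on $M$, then $\|\tr_1u\|\lesssim\cN(u)$.
\item[(ii)] If $v$ has bounded frequency on $\tM$, then
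\[
\|\tr_1v\|^2+\|W^{1/2}\tr_0v\|^2\lesssim\|v\|\,\cN(v).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $E=\|v\|\,\cN(v)$. With inner products taken on $\partial M$,
\[
\frac{d}{dx_n}\bigl(\|h\partial_nv\|^2+\langle(1-R)v,v\rangle\bigr)
=-2\operatorname{Re}\langle Pv,\partial_nv\rangle-\langle(\partial_nR)v,v\rangle .
\]
Integration against a cutoff over $x_n\geq0$ yields
\begin{equation}\label{eq:rellich}
\|\tr_1v\|^2+\langle Z\tr_0v,\tr_0v\rangle=O(E).
\end{equation}
The same computation for $u$ proves (i).

Let $\delta=2^kh^{2/3}\lesssim1$ with $k\geq0$. Take $\phi$ supported in $[-4,-1/2]$ and equal to $1$ on $[-2,-1]$. Take $\chi$ supported in $|x_n|\leq c\delta$, with $\chi(0)=1$ and $\chi'=O(1/\delta)$. For small $c$ we have $\langle(x_nR_1-Z)v_\delta,v_\delta\rangle\gtrsim\delta\|v_\delta\|^2$, so \eqref{eq:energy} gives
\[
\|hD_nv_\delta\|^2+\delta\|v_\delta\|^2\lesssim(h+h^2\delta^{-2})E .
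\]
If $\delta=h^{2/3}$, then $h^2\delta^{-2}=\delta$, and this inequality also holds for a cutoff $\phi$ equal to $1$ on $[-1,1]$. In all these cases
\[
\delta\|\phi(Z/\delta)\tr_0v\|^2\leq2\delta h^{-1}\|v_\delta\|\,\|hD_nv_\delta\|\lesssim(\delta^{1/2}+h\delta^{-3/2})E .
\]
The part of $\tr_0v$ where $Z\leq-C$ is $O(h^\infty)\|v\|$ in every Sobolev norm, because $v$ has bounded frequency. Summing over $\delta$, we get $\|W^{1/2}\one_{Z\leq h^{2/3}}\tr_0v\|^2\lesssim E$. Together with \eqref{eq:rellich}, this proves (ii).
\end{proof}

Let $\Pi=\phi_0(-h^2\Delta_{\tM})$, where $\phi_0\in C_c^\infty(\R)$ equals $1$ on $[0,4]$. Its kernel is $O(h^{-n}(1+\dist(x,\tilde x)/h)^{-N})$ for every $N$. Functions on $M$ are extended by zero to $\tM$ before $\Pi$ is applied.

\begin{lem}\label{lem:layer}
For all $u\in H^2(M)$,
\begin{equation}\label{eq:low}
\|\Pi u\|_q\lessapprox h^{-1/q}\bigl(\cN(u)+\|\tr_0u\|+\|W^{-1/2}\tr_1u\|\bigr).
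\end{equation}
If $\tr_0u=0$, then moreover
\begin{equation}\label{eq:high}
\|(1-\Pi)u\|_q\lesssim h^{-1/q}\bigl(\cN(u)+\|\tr_1u\|\bigr).
\end{equation}
\end{lem}

\begin{proof}
For dyadic $\Lambda$ with $1\leq\Lambda\lesssim1/h$, let $E_\Lambda$ be the spectral projection of $(-\Delta_{\tM})^{1/2}$ on $\{\tau:\Lambda\leq1+|\tau-1/h|<2\Lambda\}$. By \eqref{eq:cluster} on $\tM$, its $L^2\to L^q$ norm is $O(h^{-1/q}\Lambda^{1/2})$.

Let $A$ be the bracket in \eqref{eq:low}. For $\Lambda\geq2$ put $v=P^{-1}E_\Lambda u$ on $\tM$. Then $\|v\|\lesssim(h\Lambda)^{-1}\|E_\Lambda u\|$ and $\cN(v)\lesssim\Lambda\|v\|$. By \eqref{eq:green} and Lemma~\ref{lem:trace}(ii),
\[
\|E_\Lambda u\|^2=\langle u,Pv\rangle_M\lesssim h\Lambda^{1/2}\|v\|\,A .
\]
Thus $\|E_\Lambda u\|\lesssim\Lambda^{-1/2}A$, which is also true for $\Lambda=1$. Summing over the $O(\log(1/h))$ values of $\Lambda$ proves \eqref{eq:low}.

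If $\tr_0u=0$, then $P$ maps the extension of $u$ to $\one_MPu-h(\tr_1u)\delta_{\partial M}$. The $H_h^{-1}$-norm of this distribution is $O(h^{1/2})(\cN(u)+\|\tr_1u\|)$. The spectral theorem gives the same bound for the $H_h^1$-norm of $(1-\Pi)u$. Since $n\kappa<1$, the space $H_h^1$ embeds in $L^q$ with norm $O(h^{-n\kappa})$, and \eqref{eq:high} follows.
\end{proof}

\section{Airy integrals near the glancing set}\label{sec:airy}

We write $\eta=(\eta_1,\eta'')\in\R\times\R^{n-2}$; if $n=2$, the variable $\eta''$ is absent. We need the following consequence of the equivalence of glancing hypersurfaces.

\begin{thm}[Melrose \cite{Me}, Melrose and Taylor \cite{MT}]\label{thm:melrose}
For each $(x_0,\xi_0')\in S^*\partial M$ there are smooth real functions $\psi(x,\eta)$ and $e(x,\eta)>0$, defined near $(x_0,0)\in\tM\times\R^{n-1}$, such that
\[
\partial_{x'}\psi(x_0,0)=\xi_0',\qquad\det\partial_{x'}\partial_\eta\psi\neq0,
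\]
and such that, with $\zeta=\eta_1-x_ne$,
\begin{equation}\label{eq:eikonal}
|\nabla_x\psi|^2+\zeta|\nabla_x\zeta|^2=1,\qquad\langle\nabla_x\psi,\nabla_x\zeta\rangle=0
\end{equation}
wherever $x_n\geq0$ and $\zeta\geq0$.
\end{thm}

This is part of the statement recorded in \cite[Theorem~2.1]{ILLP}, restricted to energy $1$ and with the boundary value of $\zeta$ taken as the first parameter. We shall not use the transport equations.

By smoothness, the errors in \eqref{eq:eikonal} are $O(|\zeta|^\infty)$ on $M$, together with all their derivatives. On $\partial M$ the vector $\nabla_x\zeta$ is normal. Hence, on $\partial M$,
\begin{equation}\label{eq:bdry}
\partial_n\psi=0\ \text{ if }\eta_1\geq0,\qquad z(x',\partial_{x'}\psi)=\eta_1\tilde e\ \text{ with $\tilde e$ smooth and positive}.
\end{equation}

An \emph{amplitude} is a function that is bounded in $C^\infty$ uniformly in $h$ and is supported in a sufficiently small neighbourhood of the base point. All variables are tacitly restricted to such a neighbourhood. Put
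\[
\Theta(\eta)=(|\eta_1|+h^{2/3})^{1/2},\qquad\cA(t)=h^{-1/6}\Ai(-h^{-2/3}t),
\]
so that $h^2\cA''=-t\cA$. For an amplitude $a(x,\eta)$ define
\begin{align*}
J_af(x')&=h^{-\frac{n-1}2}\int e^{i\psi(x',0,\eta)/h}\,a(x',0,\eta)f(\eta)\,d\eta,\\
K_af(x)&=h^{-\frac{n-1}2}\int e^{i\psi(x,\eta)/h}\,\cA(\zeta(x,\eta))\,a(x,\eta)f(\eta)\,d\eta .
\end{align*}
Integration by parts in $x'$ bounds the kernel of $J_a^*J_a$ by $Ch^{1-n}(1+|\eta-\tilde\eta|/h)^{-n}$. Therefore
\begin{equation}\label{eq:JL2}
\|J_a\|_{L^2\to L^2}\lesssim\max_{|\alpha|\leq n}\|\partial_{x'}^\alpha a\|_\infty .
\end{equation}
This requires no regularity of $a$ in $\eta$, and it holds uniformly if $x_n=0$ is replaced by any other fixed value of $x_n$.

\begin{lem}\label{lem:weights}
For every amplitude $a$,
\[
\|W^{-1/2}J_af\|\lesssim\|\Theta^{-1}f\|,\qquad\|\Theta^{-2}J_a^*g\|\lesssim\|W^{-1}g\| .
\]
\end{lem}

\begin{proof}
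By \eqref{eq:bdry}, $ZJ_af=J_{\tilde ea}(\eta_1f)+O(h)\|f\|$. Using this for $a$ and for $a/\tilde e$, we see that $WJ_a\Theta^{-2}$ and $W^{-1}J_a\Theta^2$ are uniformly bounded. Interpolate the latter bound with \eqref{eq:JL2}, and take adjoints in the former.
\end{proof}

A Fourier transform in $\eta_1$ turns $K_a$ into an operator of Carleson--Sj\"olin type. Let $\omega=(y,\eta'')\in\R^{n-1}$, with base point $\omega_0=(\partial_{\eta_1}\psi(x_0,0),0)$. Let $\psi_0(x',\eta'')$ be the restriction of $\psi$ to $x_n=\eta_1=0$.

\begin{lem}\label{lem:phase}
There are smooth real functions $\varphi,\sigma,H$ of $(x,\omega)$, defined near $(x_0,\omega_0)$, with the following properties.
\begin{itemize}
\item[(i)] Write
\begin{gather*}
T_bV(x)=h^{-\frac{n-1}2}\int e^{i\varphi(x,\omega)/h}\,b(x,\omega)V(\omega)\,d\omega,\\
V_f(y,\eta'')=h^{-1/2}\int e^{iy\eta_1/h}f(\eta)\,d\eta_1 .
\end{gather*}
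For each amplitude $a$ there are amplitudes $b,b'$ such that $K_af=T_bV_f$ and $PK_af=hT_{b'}V_f$ on $M$, up to uniform errors $O(h^\infty)\|f\|$.
\item[(ii)] $\partial_y\varphi=-H$, $H=\sigma^2+x_ne(x,H,\eta'')$, and $|\partial_y\sigma|\approx1$.
\item[(iii)] The map $\omega\mapsto\nabla_x\varphi(x_0,\omega)$ parametrizes a piece of the unit sphere, and $\langle\nabla_x\varphi,\nabla_x\sigma\rangle\neq0$.
\item[(iv)] $\varphi=\psi_0+\sigma^3c_1+x_nc_2$, where $c_1$ and $c_2$ are smooth.
\end{itemize}
\end{lem}

\begin{proof}
We have $\cA(\zeta)=(2\pi)^{-1}h^{-1/2}\int e^{i(s^3/3-s\zeta)/h}\,ds$. Since $\zeta$ is small, a cutoff to small $s$ may be inserted with an error $O(h^\infty)$. So $K_a$ is an oscillatory integral in $(s,\eta)$ with phase $\Phi=\psi+s^3/3-s\zeta$. The errors in \eqref{eq:eikonal} vanish for $\zeta\geq0$ and are flat at $\zeta=0$, so they are smoothly divisible by $s^2-\zeta=\partial_s\Phi$. Hence $|\nabla_x\Phi|^2-1$ is a smooth multiple of $\partial_s\Phi$ on $M$. After one integration by parts in $s$, the operator $h^{-1}PK_a$ is an integral of the same kind as $K_a$.

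Now express $f$ through $V_f$. The critical points of $\Phi-y\eta_1$ in $(s,\eta_1)$ are given by
\begin{equation}\label{eq:crit}
s^2=\zeta,\qquad y=\partial_{\eta_1}\psi-s\,\partial_{\eta_1}\zeta ,
\end{equation}
and the Hessian determinant at the base point is $-1$. Let $(\sigma,H)$ be the critical point and $\varphi$ the critical value. Stationary phase gives (i); the values of $y$ away from the base point are negligible by integration by parts in $\eta_1$.

By \eqref{eq:crit}, at the base point $\sigma=H=0$, $\partial_\omega H=0$ and $\partial_y\sigma=-1$. This gives (ii). Next, $\nabla_x\varphi=\nabla_x\psi-\sigma\nabla_x\zeta$ has length $1$ on $M$. At the base point its $y$-derivative is the nonzero normal vector $\nabla_x\zeta$, and $\partial_{\eta''}\partial_{x'}\varphi=\partial_{\eta''}\partial_{x'}\psi$ has rank $n-2$. Also, at this point $\nabla_x\sigma$ and $\nabla_x\partial_{\eta_1}\psi$ differ by a normal vector, so that
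\[
\langle\nabla_x\varphi,\nabla_x\sigma\rangle=\tfrac12\partial_{\eta_1}|\nabla_x\psi|^2=-\tfrac12e^2 .
\]
This proves (iii). Finally, for $x_n=0$ we have $H=\sigma^2$ and $\varphi=\psi-H\partial_{\eta_1}\psi+\sigma^3/3$, evaluated at $\eta_1=H$. Taylor's formula gives (iv).
\end{proof}

Fix $\eps>0$, and let
\begin{equation}\label{eq:scales}
h^{1/3-\eps}\leq\theta\leq1,\qquad\rho=(h/\theta)^{1/2},
\end{equation}
so that $\rho/\theta\leq h^{3\eps/2}$. The next observation expresses the fact that chords meeting the boundary at an angle $O(\theta)$ have length $O(\theta)$. Let $x\in M$ and $|\eta_1|\lesssim\theta^2$. Let $c(y)$ satisfy $c^{(k)}=O(\rho^{-k})$ for all $k$, and be supported where $|\sigma|+x_n\geq C_1\theta$, with $C_1$ large. Then
\begin{equation}\label{eq:chord}
\int e^{i(\varphi(x,y,\eta'')+y\eta_1)/h}\,c(y)\,dy=O(h^\infty).
\end{equation}
Indeed, on the support of $c$ we have $|\eta_1-H|\approx H\gtrsim\theta^2$ and $|\partial_yH|\lesssim H^{1/2}$. Each integration by parts therefore gains a factor $h/(\theta^2\rho)=\rho/\theta$.

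\begin{lem}\label{lem:L2}
\begin{itemize}
\item[(i)] If $\chi\in C_c^\infty(\R)$, the operator obtained from $T_b$ by multiplying $b$ by $\chi(\sigma/\theta)$ has norm $O(\theta^{1/2})$ from $L^2$ to $L^2(\tM)$.
\item[(ii)] If $f$ is supported in $\{\eta_1\geq0\}$, then on $M$ we have $\cN(K_af)\lessapprox\|\Theta^{1/2}f\|$.
\end{itemize}
\end{lem}

\begin{proof}
Call the operator in (i) $T'$. The kernel of $T'^*T'$ at $(\omega,\tilde\omega)$ is an integral over $\{x:|\sigma(x,\omega)|\lesssim\theta\}$. We integrate by parts along the level sets of $\sigma(\cdot,\omega)$. By Lemma~\ref{lem:phase}(iii), the gradient of $\varphi(\cdot,\tilde\omega)-\varphi(\cdot,\omega)$ along them has size $|\omega-\tilde\omega|$. Each derivative of the amplitude along them costs $O(1+|\omega-\tilde\omega|/\theta)$. So the kernel is at most
\[
C_N\,\theta h^{1-n}\min\{1,\ h/|\omega-\tilde\omega|+h/\theta\}^N ,
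\]
and Schur's test gives (i).

If $f$ is supported in $\{0\leq\eta_1\leq\theta^2\}$, then by \eqref{eq:chord} a factor $\chi(\sigma/\theta)$ can be inserted in $T_bV_f$ and $T_{b'}V_f$ with negligible error on $M$. Hence $\cN(K_af)\lesssim\theta^{1/2}\|f\|$. A dyadic decomposition in $\Theta$, starting at $h^{1/3-\eps}$, gives (ii).
\end{proof}

\section{Decoupling and sums over Airy zeros}\label{sec:sums}

In this section $T=T_b$ for a fixed amplitude $b$, and $\theta,\rho$ are as in \eqref{eq:scales}.

We use the theorem of Bourgain and Demeter \cite[Theorem~1.1 and \S7]{BD} in the following form. Suppose that the functions $u_k$ have Fourier supports in the $\Lambda^{-2}$-neighbourhoods of boundedly overlapping $\Lambda^{-1}$-caps of a hypersurface in $\R^n$ with definite second fundamental form. Then
\[
\Bigl\|\sum_ku_k\Bigr\|_q\leq C_\eps\Lambda^\eps\Bigl(\sum_k\|u_k\|_q^2\Bigr)^{1/2},
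\]
uniformly over smooth compact families of such hypersurfaces. Variable coefficient versions are due to Beltran, Hickman and Sogge \cite{BHS} and to Iosevich, Liu and Xi \cite{ILX}. We need one on small balls, and include its proof by the usual iteration (cf.\ \cite{PS}).

\begin{lem}\label{lem:dec}
Let $\tau$ run over a grid of cubes of side $\rho$, and let $V_\tau$ be supported in $3\tau$. For every ball $B\subseteq\tM$ of radius $\theta$,
\[
\Bigl\|\sum_\tau TV_\tau\Bigr\|_{L^q(B)}\lessapprox\Bigl(\sum_\tau\|TV_\tau\|_{L^q(2B)}^2\Bigr)^{1/2}+O(h^\infty)\sum_\tau\|V_\tau\| .
\]
\end{lem}

\begin{proof}
Let $\eps'>0$ be small, and let $\Lambda\approx h^{-\eps'}$ be a power of $2$. Consider a small cube $Q$ made of grid cubes, with centre $\omega_Q$ and side $\alpha=2^k\rho\geq\Lambda^2\rho$. Put $V_Q=\sum_{\tau\subseteq Q}V_\tau$. In the coordinates $X=\partial_\omega\varphi(x,\omega_Q)$, $t=\sigma(x,\omega_0)$ we have
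\[
\varphi(x,\omega)-\varphi(x,\omega_Q)=X\cdot(\omega-\omega_Q)+\varphi_2(X,t,\omega).
\]
Here $\varphi_2$ vanishes to second order at $\omega_Q$, and $\partial_t\partial_\omega^2\varphi_2$ is definite by Lemma~\ref{lem:phase}(iii).

Tile space by boxes with sides $\Lambda^2h/\alpha$ in $X$ and $\Lambda^2h/\alpha^2$ in $t$. Their diameter is $O(\theta/\Lambda^2)$. Rescale one of them to the unit box, write $\omega=\omega_Q+\alpha\xi$, and linearize the displayed phase, divided by $h$, at the centre of the box. The nonlinear remainder is $O(\Lambda^4h/\alpha^2)=O(1)$, together with its derivatives in the rescaled variables. The frequency of the linear part is
\[
\Lambda^2\bigl(\xi+\alpha^{-1}\partial_X\varphi_2,\ \alpha^{-2}\partial_t\varphi_2\bigr).
\]
As a function of $\xi$, the term $\alpha^{-1}\partial_X\varphi_2$ is $O(\alpha)$ in $C^\infty$. So the frequency runs over the $\Lambda^2$-dilate of a hypersurface with uniformly definite second fundamental form.

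Let $Q'\subseteq Q$ be a cube of side $\alpha/\Lambda$. Multiply $e^{-i\varphi(x,\omega_Q)/h}TV_{Q'}$ by a smooth cutoff to the doubled box. Up to a negligible error, the product has Fourier support within $\Lambda^{\eps'}$ of the cap corresponding to $Q'$. We apply the Bourgain--Demeter theorem and sum over the boxes by Minkowski's inequality. This decouples $TV_Q$ into the $TV_{Q'}$ with constant $O(\Lambda^{C\eps'})$, while the domain of integration grows by $O(\theta/\Lambda^2)$.

After at most $1/\eps'$ such steps the cubes have side less than $\Lambda^2\rho$, and we finish by the Cauchy--Schwarz inequality. The total loss is $C_{\eps'}\Lambda^C$.
\end{proof}

We shall consider sequences of frequencies satisfying
\begin{equation}\label{eq:gaps}
\beta_{k+1}-\beta_k\approx\theta^{-1},\qquad|\beta_{k+1}-2\beta_k+\beta_{k-1}|\lesssim h\theta^{-4}.
\end{equation}
The first condition implies the Bessel-type inequality
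\begin{equation}\label{eq:bessel}
\int_I\Bigl|\sum_kc_ke^{it\beta_k}\Bigr|^2\,dt\lesssim\theta\sum_k|c_k|^2\qquad\text{for intervals $I$ with }|I|\lesssim\theta .
\end{equation}

\begin{lem}\label{lem:sum}
Assume \eqref{eq:gaps}, and put $\Lambda=\theta/\rho$. Let $(a_k)$ be supported in $O(\Lambda)$ consecutive integers, with $|a_k-a_{k-1}|\lesssim1/\Lambda$ for all $k$. Let $N\geq1$, and let $I$ be an interval of length $O(\theta)$ on which $|t|\lesssim N\theta$. Then $\cD(t)=\sum_ka_ke^{it\beta_k}$ satisfies
\[
\int_I|\cD(t)|\,dt\lesssim\theta N^{1/2}.
\]
\end{lem}

\begin{proof}
Note that $h\theta^{-4}=(\Lambda^2\theta)^{-1}$. Hence there is $\beta\approx1/\theta$ such that $\delta_k=\beta_k-\beta_{k-1}-\beta$ is $O((\Lambda\theta)^{-1})$ for all relevant $k$. In the identity
\[
(1-e^{it\beta})\cD(t)=\sum_k(a_k-a_{k-1}e^{-it\delta_k})\,e^{it\beta_k}
\]
the coefficients are $O(N/\Lambda)$ on $I$, and their $t$-derivatives are $O((\Lambda\theta)^{-1})$. Write each coefficient as its value at one point of $I$ plus the integral of its derivative. Then \eqref{eq:bessel} and Minkowski's inequality give $\int_I|(1-e^{it\beta})\cD|^2\lesssim\theta N^2/\Lambda$. Also $\int_I|\cD|^2\lesssim\theta\Lambda$.

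Thus the weight $m(t)=1+(\Lambda/N)|1-e^{it\beta}|$ satisfies $\int_Im^2|\cD|^2\lesssim\theta\Lambda$ and $\int_Im^{-2}\lesssim\theta N/\Lambda$. Apply the Cauchy--Schwarz inequality.
\end{proof}

We come to the central estimate of the paper.

\begin{prp}\label{prp:key}
Let $(\beta_k)$ be a finite sequence satisfying \eqref{eq:gaps} and $|h\beta_k|\lesssim\theta^2$, and let $V(y,\eta'')=\sum_ke^{iy\beta_k}c_k(\eta'')$. For every ball $B_r$ of radius $r\lesssim1$,
\[
\|TV\|_{L^q(M\cap B_r)}\lessapprox h^{-1/q}\,\theta^{1/2}\,(1+r/\theta)^\gamma\Bigl(\sum_k\|c_k\|^2\Bigr)^{1/2}.
\]
\end{prp}

\begin{proof}
We may assume $r\geq\theta$. Errors of size $O(h^\infty)(\sum_k\|c_k\|^2)^{1/2}$ will be omitted.

\emph{Step 1: decoupling.} Take a smooth partition of unity $\chi_j(y)=\chi(y/\rho-j)$, and partition the $\eta''$-space into cubes $\nu$ of side $\rho$ with centres $\eta''_\nu$. Put
\[
u_{j\nu}=T(\chi_j\one_\nu V),\qquad\omega_{j\nu}=(j\rho,\eta''_\nu),\qquad I_m=\{j:m\theta\leq j\rho<(m+1)\theta\}.
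\]
For a large constant $C$, let $\Omega_{m\nu}$ be the set of those $x\in CB_r$ for which $|\sigma(x,\omega_{j\nu})|+|x_n|\leq C\theta$ for some $j\in I_m$. Since $|\partial_y\sigma|\approx1$, for fixed $\nu$ only $O(r/\theta)$ of these sets are nonempty, and a ball of radius $\theta$ meets $O(1)$ of them.

Cover $M\cap B_r$ by boundedly overlapping balls $B$ of radius $\theta$. If $j\in I_m$, then by \eqref{eq:chord} the function $u_{j\nu}$ is negligible on $M\cap B$ unless $2B\subseteq\Omega_{m\nu}$. On each $B$ we apply Lemma~\ref{lem:dec} to the remaining terms. Summing over $B$ with Minkowski's inequality, we get
\begin{equation}\label{eq:step1}
\|TV\|_{L^q(M\cap B_r)}^2\lessapprox\sum_\nu\Bigl(\sum_m\Bigl(\sum_{j\in I_m}\|u_{j\nu}\|_{L^q(\Omega_{m\nu})}^2\Bigr)^{q/2}\Bigr)^{2/q}.
\end{equation}

\emph{Step 2: reduction to a short sum.} Let $\Lambda=\theta/\rho$, and split the indices $k$ into blocks of $\lceil\Lambda\rceil$ consecutive integers. Within a block $h\beta_k$ varies by $O(\theta\rho)$, and from one block to the next it advances by about $\theta\rho$.

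Let $j\in I_m$ and $x\in\Omega_{m\nu}$. On the support of $\chi_j\one_\nu$ we have $\partial_\omega H=O(\theta)$ by Lemma~\ref{lem:phase}(ii), hence $H(x,\omega)=H(x,\omega_{j\nu})+O(\theta\rho)$. In the variable $y/\rho$, the phase $\varphi/h+y\beta_k$ has first derivative $(h\beta_k-H)/(\theta\rho)$ and bounded higher derivatives. So the $k$th term contributes negligibly to $u_{j\nu}(x)$ unless $|h\beta_k-H(x,\omega_{j\nu})|\leq h^{-\eps'}\theta\rho$, where $\eps'>0$ is arbitrary. Thus only $O(h^{-\eps'})$ blocks matter at each $x$.

By the Cauchy--Schwarz and Minkowski inequalities, the right-hand side of \eqref{eq:step1} is at most $Ch^{-\eps'}$ times the sum of the same expressions for the individual blocks. We may therefore fix one block and one cube $\nu$, and drop $\nu$ from the notation.

Continue $(\beta_k)$ at both ends as an arithmetic progression, so that \eqref{eq:gaps} holds for all $k$. Choose $a_k\geq0$ as in Lemma~\ref{lem:sum} and equal to $1$ on the block. Choose a real bump function $\tilde\chi$ adapted to $\nu$ and equal to $1$ on $\nu$. For $c\in\ell^2L^2$ set
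\[
A_mc=\Bigl(\one_{\Omega_m}T\Bigl[\chi_j\tilde\chi\sum_ka_k^{1/2}e^{iy\beta_k}c_k\Bigr]\Bigr)_{j\in I_m}.
\]
It remains to prove that
\begin{equation}\label{eq:goal}
\Bigl(\sum_m\|A_mc\|_{\ell^2L^q}^q\Bigr)^{1/q}\lesssim h^{-1/q}\theta^{1/2}(r/\theta)^\gamma\|c\|_{\ell^2L^2},
\end{equation}
where the $\ell^2$-norm in $j$ is taken outside the $L^q$-norm.

\emph{Step 3: dispersion.} Lemma~\ref{lem:L2}(i) and \eqref{eq:bessel} each contribute a factor $\theta^{1/2}$ to the norm of $A_m$ into $\ell^2L^2$. Hence
\begin{equation}\label{eq:22}
\|A_mA_{\tilde m}^*\|_{\ell^2L^2\to\ell^2L^2}\lesssim\theta^2 .
\end{equation}
Let $N=1+|m-\tilde m|$. For $j\in I_m$ and $\tilde\jmath\in I_{\tilde m}$, the $(j,\tilde\jmath)$ entry of $A_mA_{\tilde m}^*$ has, at $(x,\tilde x)\in\Omega_m\times\Omega_{\tilde m}$, the kernel
\[
h^{1-n}\iint\chi_j(y)\chi_{\tilde\jmath}(\tilde y)\,\cD(y-\tilde y)\,\mathcal I\,dy\,d\tilde y,
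\]
where
\begin{gather*}
\mathcal I=\int e^{i\Psi(\eta'')/h}\,b(x,y,\eta'')\,\overline{b(\tilde x,\tilde y,\eta'')}\,\tilde\chi(\eta'')^2\,d\eta'',\\
\Psi(\eta'')=\varphi(x,y,\eta'')-\varphi(\tilde x,\tilde y,\eta'').
\end{gather*}
We claim that
\begin{equation}\label{eq:disp}
|\mathcal I|\lesssim\rho^{n-2}N^{-(n-2)/2}.
\end{equation}

This is trivial if $N\lesssim1$ or $n=2$. Otherwise $d=|x'-\tilde x'|\gtrsim N\theta$, because $|\partial_y\sigma|\approx1$ and $|\sigma|+|x_n|=O(\theta)$ at both points. By Lemma~\ref{lem:phase}(iv),
\[
\frac\Psi d=\frac{\psi_0(x',\cdot)-\psi_0(\tilde x',\cdot)}d+O(1/N)\qquad\text{in }C^2
\]
on the support of $\tilde\chi$. The first term on the right is $C^2$-close to $v\cdot\partial_{x'}\psi_0(x_0,\cdot)$, where $v=(x'-\tilde x')/d$. By Theorem~\ref{thm:melrose} and \eqref{eq:bdry}, the map $\partial_{x'}\psi_0(x_0,\cdot)$ parametrizes a piece of the unit sphere of $T_{x_0}^*\partial M$. A nonzero linear function on a sphere has definite Hessian at its critical points. Hence, on the support of $\tilde\chi$, either the gradient of $\Psi/d$ is bounded below, or its Hessian is uniformly definite.

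In the variable $\eta''/\rho$ the phase $\Psi/h$ equals $d/\theta$ times $\Psi/(d\rho^2)$. The derivatives of order at least two of the latter function are bounded, since $\rho\lesssim d$. So \eqref{eq:disp} follows by integration by parts in the first case, and by stationary phase in the second.

By Lemma~\ref{lem:sum}, the matrix with entries $\iint\chi_j(y)\chi_{\tilde\jmath}(\tilde y)|\cD(y-\tilde y)|\,dy\,d\tilde y$ has row and column sums $O(\rho\theta N^{1/2})$. Schur's test and \eqref{eq:disp} give
\begin{equation}\label{eq:1inf}
\|A_mA_{\tilde m}^*\|_{\ell^2L^1\to\ell^2L^\infty}\lesssim\theta\,(h\theta)^{-(n-1)/2}N^{-(n-3)/2}.
\end{equation}

\emph{Step 4: summation.} Interpolating \eqref{eq:22} and \eqref{eq:1inf} with weights $1-2\kappa$ and $2\kappa$, we obtain
\[
\|A_mA_{\tilde m}^*\|_{\ell^2L^{q'}\to\ell^2L^q}\lesssim h^{-2/q}\,\theta\,N^{-(n-3)\kappa}.
\]
The case $m=\tilde m$, summed over the $O(r/\theta)$ values of $m$, gives \eqref{eq:goal} with the exponent $1/q$ in place of $\gamma$. On the other hand,
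\[
\Bigl(\sum_{N\lesssim r/\theta}N^{-(n-3)\kappa q/2}\Bigr)^{2/q}=\Bigl(\sum_{N\lesssim r/\theta}N^{-\frac{n-3}{n-1}}\Bigr)^{(n-1)\kappa}\lesssim(r/\theta)^{2\kappa}.
\]
So Young's inequality in $m$ and the $TT^*$ argument give \eqref{eq:goal} with the exponent $\kappa$ as well.
\end{proof}

Let $-\alpha_1>-\alpha_2>\dots$ be the zeros of $\Ai$, and let $\beta_k=h^{-1/3}\alpha_k$, so that the zeros of $\cA$ are the numbers $h\beta_k$. The classical asymptotics of the Airy function \cite[Chapter~11]{Ol} give
\begin{equation}\label{eq:zeros}
\alpha_k=(3\pi(4k-1)/8)^{2/3}+O(k^{-4/3})
\end{equation}
and, for $\eta_1\geq0$,
\begin{equation}\label{eq:airy}
|h\cA'(\eta_1)+i\Theta\cA(\eta_1)|\approx\Theta^{1/2},\qquad|\cA(\eta_1)|\approx\Theta^{1/2}\min_k|\eta_1/h-\beta_k| .
\end{equation}
When $\cA$ or $\cA'$ multiplies a function of $\eta$, its argument is understood to be $\eta_1$.

\begin{cor}\label{cor:key}
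Let $w>0$, and let $f$ be supported in $\{\eta_1\geq0,\ \Theta\geq w\}$. For every amplitude $a$ and every ball $B_r$ of radius $r\lesssim1$,
\[
\|K_af\|_{L^q(M\cap B_r)}\lessapprox h^{-1/q}(1+r/w)^\gamma\bigl(\|\Theta^{1/2}f\|+\|\cA f\|\bigr).
\]
\end{cor}

\begin{proof}
Divide $\{\eta_1\geq0\}$ into cells, the $k$th cell consisting of the points whose nearest zero of $\cA$ is $h\beta_k$. Put $c_k(\mu,\eta'')=f(h(\beta_k+\mu),\eta'')$ if $h(\beta_k+\mu)$ lies in the $k$th cell, and $c_k(\mu,\eta'')=0$ otherwise.

Suppose first that $f$ is supported in the cells with $k_0\leq k<2k_0$, where $k_0\geq h^{-3\eps}$. There $\Theta\approx\theta:=(hk_0)^{1/3}$, so $\theta\gtrsim w$ unless $f=0$. We have
\[
V_f=h^{1/2}\int_{|\mu|\lesssim1/\theta}\sum_ke^{iy(\beta_k+\mu)}c_k(\mu,\eta'')\,d\mu .
\]
By \eqref{eq:zeros}, Proposition~\ref{prp:key} applies to each of the sequences $(\beta_k+\mu)_k$. By the Cauchy--Schwarz inequality and \eqref{eq:airy},
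\begin{align*}
(h\theta)^{1/2}\int\|c(\mu)\|_{\ell^2L^2}\,d\mu&\lesssim\Bigl(h\theta\int(1+\mu^2)\|c(\mu)\|_{\ell^2L^2}^2\,d\mu\Bigr)^{1/2}\\
&\approx\|\Theta^{1/2}f\|+\|\cA f\| .
\end{align*}
In view of Lemma~\ref{lem:phase}(i), this proves the estimate for such $f$. There are $O(\log(1/h))$ dyadic ranges of $k$. Each of the $O(h^{-3\eps})$ remaining cells is treated separately in the same way, with $\theta=h^{1/3-\eps}$ and a sequence of one term. The total loss is $h^{-C\eps}$, and $\eps$ is arbitrary.
\end{proof}

\section{Local estimates for spectral clusters}\label{sec:cluster}

The Dirichlet condition forces the Neumann data of a spectral cluster to concentrate near the zeros of $\cA$, to exactly the extent that Corollary~\ref{cor:key} requires.

\begin{lem}\label{lem:conc}
Let $u$ have bounded frequency on $M$, let $a$ be an amplitude, and put $f=J_a^*\tr_1u$. Then
\[
\|f\|+\|\Theta^{-1/2}\cA f\|_{L^2(\eta_1\geq0)}+\|\Theta^{-1}f\|_{L^2(\eta_1<0)}\lessapprox\cN(u).
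\]
\end{lem}

\begin{proof}
The first term is bounded by Lemma~\ref{lem:trace}(i) and \eqref{eq:JL2}. For any test function $f'$ we have $\tr_0K_af'=J_a(\cA f')$. Since $\tr_0u=0$, formula \eqref{eq:green} gives
\begin{equation}\label{eq:test}
|\langle f,\cA f'\rangle|\lesssim\cN(u)\,\cN(K_af').
\end{equation}
Together with Lemma~\ref{lem:L2}(ii), this bounds the second term.

For the third term fix $\eps>0$. On $\{\eta_1\leq-h^\eps\}$ we simply use $\Theta^{-1}\leq h^{-\eps/2}$. Let now $f''$ be supported in $\{-h^\eps<\eta_1<0\}$, and take $f'=f''/\cA$. For $Y,t\geq0$ one has
\[
\frac{|\Ai^{(k)}(Y+t)|}{\Ai(Y)}\lesssim(1+Y+t)^{k/2}\exp\bigl(-c\,t\,(1+Y+t)^{1/2}\bigr),
\]
since $-\Ai'/\Ai\approx(1+Y)^{1/2}$ on $[0,\infty)$. We use this with $Y=h^{-2/3}|\eta_1|$ and $t=h^{-2/3}x_ne$. It shows that $\cA(\zeta)/\cA(\eta_1)$ and $h\cA'(\zeta)/\cA(\eta_1)$, with all their $x'$-derivatives, are $O(\exp(-cx_nh^{-2/3}))$ on $M$.

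The function $e^{-i\psi/h}P(e^{i\psi/h}\cA(\zeta)a)$ is a combination of $\cA(\zeta)$ and $h\cA'(\zeta)$. By \eqref{eq:eikonal}, its coefficients and their derivatives are $O(h+|\zeta|^\infty)=O(h+x_n^2)$. Applying \eqref{eq:JL2} for each $x_n$ and integrating, we get $\cN(K_af')\lesssim h^{1/3}\|f''\|$. By \eqref{eq:test}, the norm of $f$ on $\{-h^\eps<\eta_1<0\}$ is $O(h^{1/3})\cN(u)$. This suffices, as $\Theta\geq h^{1/3}$.
\end{proof}

The following proposition is our substitute for \eqref{eq:cluster}.

\begin{prp}\label{prp:cluster}
Let $u$ have bounded frequency on $M$, let $h^{1/3}\leq w\leq1$, and let $B_r\subseteq M$ be a ball of radius $r$, where $h^{1/2}\lesssim r\lesssim1$. Then
\[
\|u\|_{L^q(B_r)}\lessapprox h^{-1/q}(1+r/w)^\gamma\bigl(\cN(u)+w\|W^{-1}\tr_1u\|\bigr).
\]
If $w=h^{1/3}$, the last term can be omitted.
\end{prp}

\begin{proof}
Let $g=\tr_1u$. Let $A$ be the last bracket in the statement, or $A=\cN(u)$ if $w=h^{1/3}$.

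Cover $S^*\partial M$ by finitely many small charts of Theorem~\ref{thm:melrose}, indexed by $\iota$. In each of them choose an amplitude $a_\iota$ which equals $1$ near the base point and is independent of $x_n$ near $x_n=0$. For any amplitude $b_\iota$, the product $J_{-ea_\iota}J_{b_\iota}^*$ is a semiclassical pseudodifferential operator on $\partial M$. Its principal symbol at $(x',\partial_{x'}\psi)$ is $a_\iota\overline{b_\iota}$ times a nonvanishing factor. Using a partition of unity, we choose the $b_\iota$ so that these symbols add up to $1$ near $\{z=0\}$. With $f_\iota=J_{b_\iota}^*g$ we then have
\[
g=g_0+\sum_\iota J_{-ea_\iota}f_\iota,\qquad g_0=ZEg+O(h)\|g\|,
\]
where $E$ is a semiclassical pseudodifferential operator of order $-2$. In particular $\|W^{-1/2}g_0\|\lesssim\|g\|\lesssim A$.

Let $\Gamma=\{\eta_1\geq0,\ \Theta\geq w\}$, and define on $M$
\[
u_1=\sum_\iota K_{a_\iota}f_\iota^\sharp,\qquad f_\iota^\sharp=\frac{\one_\Gamma\,f_\iota}{h\cA'+i\Theta\cA}.
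\]
By \eqref{eq:airy} and Lemma~\ref{lem:conc},
\begin{equation}\label{eq:sharp}
\|\Theta^{1/2}f_\iota^\sharp\|+\|\cA f_\iota^\sharp\|\lessapprox A .
\end{equation}
Hence $\cN(u_1)+\|\tr_0u_1\|\lessapprox A$, by Lemma~\ref{lem:L2}(ii) and \eqref{eq:JL2}. By \eqref{eq:bdry} we have $\tr_1K_{a_\iota}f_\iota^\sharp=J_{-ea_\iota}(h\cA'f_\iota^\sharp)$, so that
\[
\tr_1(u-u_1)=g_0+\sum_\iota J_{-ea_\iota}\bigl(i\Theta\cA f_\iota^\sharp+(1-\one_\Gamma)f_\iota\bigr).
\]
The set $\{\Theta<w\}$ is empty if $w=h^{1/3}$. Otherwise Lemma~\ref{lem:weights} gives
\[
\|\Theta^{-1}f_\iota\|_{L^2(\Theta<w)}\leq w\|\Theta^{-2}f_\iota\|\lesssim w\|W^{-1}g\| .
\]
From this, \eqref{eq:sharp}, and Lemmas~\ref{lem:weights} and \ref{lem:conc}, we conclude that $\|W^{-1/2}\tr_1(u-u_1)\|\lessapprox A$.

Now write $u=(1-\Pi)u+\Pi(u-u_1)+\Pi u_1$. By Lemma~\ref{lem:layer}, the first two terms have $L^q$-norm $\lessapprox h^{-1/q}A$. The kernel bound for $\Pi$ gives
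\[
\|\Pi u_1\|_{L^q(B_r)}\lesssim\|u_1\|_{L^q(M\cap CB_r)}+O(h^\infty)\|u_1\|,
\]
and Corollary~\ref{cor:key} with \eqref{eq:sharp} completes the proof.
\end{proof}

On very small balls a factor $h^{-\eps}$ would be too expensive, but there it is enough to freeze the coefficients.

\begin{lem}\label{lem:small}
Let $\lambda$ be large and $\lambda^{-1}\leq r\leq\lambda^{-1/2}$. Suppose that the $\sqrt L$-spectrum of $u$ lies in an interval of length $O(1/r)$ whose points are comparable to $\lambda$. Then $\|u\|_{L^q(B_r)}\lesssim\lambda^{1/q}r^{-1/2}\|u\|$ for every ball $B_r\subseteq M$ of radius $r$.
\end{lem}

\begin{proof}
We may assume that $\lambda$ lies in the interval. Take local coordinates, of the form $(x',x_n)$ if $B_r$ is near the boundary, and let $\Delta_0$ be the principal part of $\Delta$ frozen at the centre of $B_r$. Let $v$ be the product of $u$ and a cutoff adapted to $B_r$, extended as an odd function of $x_n$ if its support meets the boundary. Then $v\in H^2(\R^n)$ and
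\[
\|(\Delta_0+\lambda^2)v\|\lesssim(\lambda/r+r\lambda^2)\|u\|\lesssim(\lambda/r)\|u\| .
\]
Consider the part of $v$ whose frequencies lie at distance about $2^k/r\lesssim\lambda$ from the characteristic ellipsoid (at most $1/r$ if $k=0$). By the Stein--Tomas theorem, its $L^q$-norm is $O(\lambda^{1/q}(2^k/r)^{1/2}2^{-k})\|u\|$. By Sobolev embedding, the remaining frequencies contribute $O(\lambda^{n\kappa-1}r^{-1})\|u\|$. These bounds add up to $O(\lambda^{1/q}r^{-1/2})\|u\|$.
\end{proof}

\section{The angle of incidence over long times}\label{sec:angle}

To use Proposition~\ref{prp:cluster} with $w>h^{1/3}$, we must show that waves issuing from the interior stay away from the glancing set. The reason is that $zr_1^{-2/3}$ is almost conserved by the billiard flow. This is the adiabatic invariant familiar from the work of Lazutkin \cite{La} and Melrose \cite{Me}. In functions of $P$, the operator is understood to be $h^2L-1$.

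\begin{prp}\label{prp:angle}
Let $\eps>0$, $\chi\in C_c^\infty(\R)$ and $h^{1/3}\leq w\leq h^\eps$. If $f$ is supported at distance at least $h^{-\eps}w$ from $\partial M$, then
\[
\sup_{|t|\leq h^\eps/w}\bigl\|\one_{|Z|\leq w}\tr_1\bigl(e^{-itP/h}\chi(h^{-2/3}P)f\bigr)\bigr\|=O(h^\infty)\|f\| ,
\]
uniformly in $w$ and $f$.
\end{prp}

\begin{proof}
Let $\|f\|=1$, $t_0=h^\eps/w$ and $u(t)=e^{-itP/h}\chi(h^{-2/3}P)f$. Define
\[
m_\chi(w')=\sup_{|t|\leq t_0}\|\one_{|Z|\leq w'}u(t)\|_{L^2(x_n\leq w')}.
\]
The function $h^{-2/3}Pu$ has the same form as $u$, with $\chi$ replaced by $\tilde\chi(s)=s\chi(s)$. Put $m^*=m_\chi(Cw)+m_{\tilde\chi}(Cw)$, where $C$ is a large constant. We shall prove that
\begin{equation}\label{eq:recursion}
m_\chi(w)\lesssim(t_0w+w^{1/2})\,m^*+O(h^\infty).
\end{equation}
The proof applies to every $\chi$, and also with $w$ replaced by any fixed multiple of it. Since $t_0w+w^{1/2}\lesssim h^{\eps/2}$, iteration then gives $m_\chi(w)=O(h^\infty)$. As $\|\partial_n^2u\|\lesssim h^{-2}$, the proposition follows by interpolation and the trace inequality in $x_n$.

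\emph{Step 1: localization.} We use symbols on $T^*\partial M$ that lose a factor $w^{-1}$ with each derivative. Since $w\geq h^{1/3}$, they belong to the class $S_{1/3}$ of \cite{Zw}, and each further term in a symbolic expansion gains $hw^{-2}\leq w$. The operators $\phi(Z/w)$ belong to this calculus.

For every $C_0$ there is $C_1$ such that, for a small fixed $c>0$,
\begin{equation}\label{eq:elliptic}
\|\one_{|Z|\leq C_0w}(hD_n)^ku(t)\|_{L^2(C_1w\leq x_n\leq c)}=O(h^\infty),\qquad k=0,1,2.
\end{equation}
It is enough to check this for each of the polynomially many eigenfunctions $v$ that occur in $u$; they satisfy $Pv=\mu v$ with $\mu=O(w^2)$. Apply \eqref{eq:energy} with $\delta=w$ and a spatial cutoff supported in $C_1w/2<x_n<2c$. By strict convexity, if $C_1$ is large, the left-hand side controls $\|hD_nv_\delta\|^2+w\|v_\delta\|^2$, and the term containing $\mu$ can be absorbed. The rest of the right-hand side is $O(h/w)\|v_\delta'\|^2+O(h^\infty)$, where $v_\delta'$ is defined with slightly larger cutoffs. Each enlargement thus gains $hw^{-2}$, and iteration proves \eqref{eq:elliptic} for $k=0,1$. The case $k=2$ follows from the equation.

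Applying \eqref{eq:energy} to $u(t)$, with a cutoff to $x_n\lesssim w$, we also get
\begin{equation}\label{eq:cacc}
\|\one_{|Z|\leq C_0w}\,hD_nu(t)\|_{L^2(x_n\leq2C_1w)}\lesssim w^{1/2}m^*+O(h^\infty),
\end{equation}
provided that $C$ is large compared with $C_0$ and $C_1$.

\emph{Step 2: an almost commuting operator.} We work in the region $x_n\lesssim w$. Let $\cS$ be the class of symbols of the form $a(x_n/w,z/w,x',\xi')$, with $a$ uniformly smooth and compactly supported in its second argument. Let $r_{x_n}=1-z+x_nr_1+O(x_n^2)$ be the principal symbol of $R(x_n)$, and let $X_{x_n}=\{r_{x_n},\cdot\}$ be its Hamilton field on $T^*\partial M$. Then $X_{x_n}z=x_nX_0r_1+O(x_n^2)$, so $X_{x_n}$ preserves $\cS$. Moreover, $\varrho=zr_1^{-2/3}$ satisfies
\begin{equation}\label{eq:rho}
X_{x_n}\varrho=c_*(3x_nr_1-2z)+O(w^2),\qquad c_*=\tfrac13r_1^{-5/3}X_0r_1,
\end{equation}
where $|z|\lesssim w$. Choose $\phi\in C_c^\infty(\R)$ such that $\phi(\varrho/w)=1$ for $|z|\leq3w$, and define symbols in $\cS$ by
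\[
a_0=\phi(\varrho/w),\qquad a_1=c_*\phi'(\varrho/w),\qquad a_2=-\frac1{2w^2}\int_0^{x_n}s\,X_sa_1\,ds .
\]
Let $C_0$ be such that they are supported in $|z|\leq C_0w/2$. Put
\[
G_0=\Op(a_0),\qquad G_1=\frac{x_n}w\Op(a_1)\,hD_n,\qquad G_2=w\Op(a_2).
\]

Below, $O(w)$ stands for a tangential operator of norm $O(w)$ that is microlocalized in $|z|\leq C_0w/2$. By \eqref{eq:rho},
\[
\frac ih[P,G_0]=\frac1w\Op\bigl(a_1(3x_nr_1-2z)\bigr)+O(w).
\]
Next, using $(hD_n)^2=P+Z-x_nR_1$,
\begin{align*}
\frac ih[P,G_1]&=\frac1w\Op(a_1)\bigl(2(hD_n)^2-x_n\partial_nR\bigr)+\frac{x_n}w\,\frac ih[R,\Op(a_1)]\,hD_n\\
&=\frac2w\Op(a_1)P+\frac1w\Op\bigl(a_1(2z-3x_nr_1)\bigr)\\
&\qquad+\frac{x_n}w\Op(X_{x_n}a_1)\,hD_n+O(w)+O(w)\,hD_n .
\end{align*}
Finally,
\[
\frac ih[P,G_2]=-\frac{x_n}w\Op(X_{x_n}a_1)\,hD_n+O(w).
\]
Adding these identities, we find
\begin{equation}\label{eq:comm}
\frac ih[P,G_0+G_1+G_2]=\frac2w\Op(a_1)P+O(w)+O(w)\,hD_n .
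\end{equation}

\emph{Step 3: proof of \eqref{eq:recursion}.} Let $G=\chi_1(x_n/w)(G_0+G_1+G_2)$, where the cutoff $\chi_1$ equals $1$ on $[0,C_1]$ and vanishes beyond $2C_1$. The terms of $[P,G]u$ in which $\chi_1$ is differentiated are negligible by \eqref{eq:elliptic}. Since $h^{2/3}\leq w^2$, we get from \eqref{eq:comm} and \eqref{eq:cacc} that
\[
h^{-1}\|[P,G]u(t)\|\lesssim w\,m^*+O(h^\infty),\qquad|t|\leq t_0 .
\]
The function $Gu(t)$ vanishes on $\partial M$, so it lies in the domain of $L$. By Duhamel's formula,
\[
\|Gu(t)\|\lesssim\|Gu(0)\|+t_0w\,m^*+O(h^\infty).
\]

The Fourier transform of the even function $\tau\mapsto\chi(h^{-2/3}(h^2\tau^2-1))$ decays rapidly at scale $h^{1/3}$. By finite propagation speed, $u(0)=O(h^\infty)$ in $L^2$ on $\{x_n\leq h^{-\eps}w/2\}$. By interpolation the same holds for $hD_nu(0)$. Hence $\|Gu(0)\|=O(h^\infty)$.

To conclude, note that $\one_{|Z|\leq w}G_0=\one_{|Z|\leq w}+O(h^\infty)$, while $G_1u$ and $G_2u$ have norm $O(w^{1/2})m^*+O(h^\infty)$ on $\{x_n\leq w\}$, by \eqref{eq:cacc}. This proves \eqref{eq:recursion}.
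\end{proof}

\section{Summation over boundary layers}\label{sec:end}

Fix an even function $\chi_*\in C_c^\infty(\R\setminus\{0\})$ with $\chi_*\geq0$ and $\chi_*=1$ on $[1/16,8]$. Fix also a nonnegative $\varpi\in C_c^\infty(-1,1)$ whose integer translates add up to $1$. Given a large $\lambda$ and $r\geq1/\lambda$, put $\Lambda=1/r$ if $r<\lambda^{-1/2}$ and $\Lambda=1$ otherwise, and set
\[
\varpi_m(\tau)=\chi_*(\tau/\lambda)\,\varpi(\tau/\Lambda-m).
\]

\begin{lem}\label{lem:layers}
Let $\eps>0$, let $B\subseteq M$ be a ball of radius $r$ (possibly $B=M$), and let $f\in L^q$ be supported in $2B$. There are finitely many functions $f_a$, with
\begin{equation}\label{eq:fa}
\sum_a\|f_a\|\lesssim(\lambda r)^\eps\,r^{n\kappa}(1+r)^{-1/2}\|f\|_q,
\end{equation}
such that, for all $N$ and all bounded $G$ with Fourier support in $[-r,r]$,
\begin{multline}\label{eq:local}
\|\chi_*(\sqrt L/\lambda)G(\sqrt L)f\|_{L^q(B)}\lesssim\lambda^{1/q}\Lambda^{1/2}\sum_{a,m}\|(\varpi_mG)(\sqrt L)f_a\|\\
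+C_N(\lambda r)^{-N}\|G\|_\infty\|f\|_q .
\end{multline}
\end{lem}

\begin{proof}
If $r<\lambda^{-1/2}$, take the single function $f$, and use Lemma~\ref{lem:small} and H\"older's inequality.

Let $r\geq\lambda^{-1/2}$, so that $\lambda\leq(\lambda r)^2$. Put $r_0=\min\{r,1\}$ and $\eps'=\eps/10$. For $a=2^k/\lambda\lesssim1$ with $k\geq1$, let $M_a$ be the set where $a\leq\dist(\cdot,\partial M)<2a$. Let $M_{1/\lambda}$ be the set where $\dist(\cdot,\partial M)<2/\lambda$. Define
\[
f_a=\lambda^{3\eps'}(1+r)^\gamma(1+r_0/a)^\gamma\,\one_{M_a}f .
\]
The set $M_a\cap2B$ has measure $O(r_0^n(1+r_0/a)^{-1})$. Since $\gamma\leq\kappa$ and $\gamma\leq n\kappa-1/2$, H\"older's inequality gives
\[
\|f_a\|\lesssim\lambda^{3\eps'}(1+r)^\gamma r_0^{n\kappa}\|f\|_q\lesssim\lambda^{3\eps'}r^{n\kappa}(1+r)^{-1/2}\|f\|_q .
\]
There are $O(\log\lambda)$ layers, and \eqref{eq:fa} follows.

Now fix $a$ and $m\approx\lambda$, and set
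\begin{gather*}
h=1/m,\qquad u=(\varpi_mG)(\sqrt L)\one_{M_a}f,\\
w=\max\bigl\{h^{1/3},\ h^{2\eps'}\min\{a,(1+r)^{-1}\}\bigr\}.
\end{gather*}
Then $\cN(u)\lesssim\|u\|$ and $1+r_0/w\lesssim h^{-2\eps'}(1+r)(1+r_0/a)$. If $w=h^{1/3}$, Proposition~\ref{prp:cluster} gives
\begin{equation}\label{eq:piece}
\|u\|_{L^q(B)}\lesssim\lambda^{1/q}\|(\varpi_mG)(\sqrt L)f_a\| .
\end{equation}

Suppose that $w>h^{1/3}$. Then $1+r\leq h^{2\eps'}/w$, and $M_a$ is at distance at least $h^{-2\eps'}w$ from the boundary. We can write
\[
(\varpi_mG)(\sqrt L)=\tilde G(P/h)\,\chi(h^{-2/3}P),
\]
where $\chi$ is a fixed cutoff equal to $1$ near $0$, and $\tilde G$ is supported in a fixed interval. By Bernstein's inequality, $\tilde G^{(k)}=O((1+r)^k)\|G\|_\infty$. So the Fourier transform of $\tilde G$ has integral $O(h^\infty)\|G\|_\infty$ over $|t|\geq h^{\eps'}/w$. By Fourier inversion, Proposition~\ref{prp:angle} and Lemma~\ref{lem:trace}(i),
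\[
\|\one_{|Z|\leq w}\tr_1u\|=O(h^\infty)\|G\|_\infty\|f\| .
\]
Hence $w\|W^{-1}\tr_1u\|\lesssim\|u\|+O(h^\infty)\|G\|_\infty\|f\|$. Proposition~\ref{prp:cluster} again gives \eqref{eq:piece}, now with an error $O(\lambda^{-\infty})\|G\|_\infty\|f\|_q$. This error is admissible, because $r\lesssim\lambda^{1/3}$ in the present case. Summing over $a$ and $m$ proves \eqref{eq:local}.
\end{proof}

The Dirichlet heat kernel satisfies Gaussian upper bounds. Consequently, if $F$ is an even Schwartz function, then $F(\sqrt L/\lambda)$ is bounded on every $L^p$ and is dominated by the Hardy--Littlewood maximal operator. The bounds are uniform in $\lambda$ and depend on finitely many seminorms of $F$.

\begin{proof}[Proof of Proposition~\ref{prp:main}]
For bounded $\lambda$ only finitely many eigenfunctions are involved. The estimates then follow from the embeddings $W_2^s\subseteq L^\infty$ and $W_1^s\subseteq L^2$, which hold because $s>1/2$. So let $\lambda$ be large.

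Extend $F$ evenly and take a Littlewood--Paley decomposition $F=\sum_{j\geq0}F_j$. Here $F_j$ is even, has Fourier support in $[-2^{j-1},2^{j-1}]$, and satisfies $\|F_j\|_k\lesssim2^{-js}\|F\|_{W_k^s}$ for $k=1,2$. Put $r=2^j/\lambda$ and $G_t(\tau)=F_j(t\tau/\lambda)$ for $1\leq t\leq2$. By finite propagation speed, the kernel of $G_t(\sqrt L)$ is supported within distance $r$ of the diagonal. Covering $M$ by balls of radius $r$ with boundedly overlapping doubles, we are reduced to estimating $G_t(\sqrt L)f$ on one such ball $B$, for $f$ supported in $2B$. All Schwartz seminorms of $(1-\chi_*)F_j(t\cdot)$ are $O(2^{-jN})\|F\|_1$, so we may insert the factor $\chi_*(\sqrt L/\lambda)$.

Let $p=q$. By the Plancherel--P\'olya inequality,
\[
\Lambda\sum_m\|\varpi_mG_t\|_\infty^k\lesssim(1+r)\|G_t\|_k^k\approx(1+r)\lambda\|F_j\|_k^k,\qquad k=1,2 .
\]
The case $k=2$, with the Cauchy--Schwarz inequality and orthogonality, gives
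\[
\Lambda^{1/2}\sum_m\|(\varpi_mG_1)(\sqrt L)f_a\|\lesssim(1+r)^{1/2}\lambda^{1/2}\|F_j\|_2\|f_a\| .
\]
In the same way, the case $k=1$ gives
\begin{multline*}
\Lambda\Bigl(\sum_m\|(\varpi_mG_t)(\sqrt L)f_a\|\Bigr)^2\\
\lesssim(1+r)\lambda\|F_j\|_1\,\bigl\langle\chi_*(\sqrt L/\lambda)\,|G_t|(\sqrt L)f_a,f_a\bigr\rangle ,
\end{multline*}
and the integral of the last inner product over $t\in[1,2]$ is $O(\|F_j\|_1)\|f_a\|^2$.

We insert these bounds in Lemma~\ref{lem:layers}, using $1/q+1/2=n\kappa=s(q)$ and, for \eqref{eq:main2}, Minkowski's inequality. For $p=q$, the contribution of $F_j$ is then at most
\begin{equation}\label{eq:Fj}
C\bigl(2^{j(s(p)+\eps)}\|F_j\|_k+2^{-j}\|F\|_1\bigr)\|f\|_p ,
\end{equation}
with $k=2$ in \eqref{eq:main1} and $k=1$ in \eqref{eq:main2}. The factor $2^{-j}$ may be replaced by $C_N2^{-jN}$ for any $N$.

For $p=\infty$ the estimate \eqref{eq:cluster} holds on $M$, by \cite{So02}. It gives the analogue of Lemma~\ref{lem:layers} with $\Lambda=1$, the single function $f$, and the exponents $(n-1)/2$ and $n/2$ in place of $1/q$ and $n\kappa$. So \eqref{eq:Fj} holds for $p=\infty$ too. By interpolation, for $q\leq p\leq\infty$ the contribution of $F_j$ is $O(2^{j(s(p)+\eps-s)})\|F\|_{W_k^s}\|f\|_p$. We take $\eps<s-s(p)$ and sum over $j$.
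\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i) we use a criterion of Sikora, Yan and Yao \cite[Theorem~3.3]{SYY}, which applies to operators with Gaussian heat kernel bounds. Let $2<p_1<\infty$ and $s_1>\max\{s(p_1),1/2\}$, and suppose that \eqref{eq:main1} holds with exponents $p_1$ and $s_1$. The criterion says that \eqref{eq:horm} with $s>s_1$ then implies the boundedness of $F(\sqrt L)$ on $L^p$ for $p_1'<p<p_1$. Given $p$ and $s$ as in (i), choose $p_1>\max\{p,p'\}$ and $s_1$ such that $s(p_1)<s_1<s$, and apply Proposition~\ref{prp:main}.

For (ii), write $(1-\tau^2)_+^\delta=\sum_{k\geq0}2^{-k\delta}F^k(\tau)$ for $\tau\geq0$. Here $F^0$ is the restriction of an even function in $C_c^\infty(\R)$, and for $k\geq1$ the function $F^k$ is a bump adapted to an interval of length $O(2^{-k})$ in $[1/4,1]$. The term $k=0$ is controlled by the Hardy--Littlewood maximal operator.

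Let $k\geq1$ and $s(p)<s<\delta+1/2$. Both $F^k$ and $2^{-k}\tau(F^k)'(\tau)$ have $W_1^s$-norm $O(2^{k(s-1)})$. The elementary inequality
\[
\sup_{[1,2]}|v|\lesssim2^{k/2}\bigl(\|v\|_{L^2[1,2]}+2^{-k}\|v'\|_{L^2[1,2]}\bigr)
\]
and \eqref{eq:main2} therefore give
\[
\Bigl\|\sup_{1\leq t\leq2}|F^k(t\sqrt L/\lambda)f|\Bigr\|_p\lesssim2^{k(s-1/2)}\|\chi_*(\sqrt L/\lambda)f\|_p .
\]
We bound the supremum over dyadic $\lambda$ by the $\ell^p$-norm. The $\ell^p$-norm of the numbers $\|\chi_*(\sqrt L/\lambda)f\|_p$ is $O(\|f\|_p)$, by interpolation between $p=2$ and $p=\infty$. Hence $\sup_{\lambda>0}|F^k(\sqrt L/\lambda)f|$ has $L^p$-norm $O(2^{k(s-1/2)})\|f\|_p$. Since $\delta>s-1/2$, the series in $k$ converges.
\end{proof}

\end{document}
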